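\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\Tor}{\operatorname{Tor}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\ii}{\mathrm i}

\begin{document}
\begin{center}{\large\bf
Skein modules of closed 3-manifolds and Langlands duality:\\
the case of an arbitrary semisimple group.}
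\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Every semisimple group $G$ gives a system of skein relations, and so a skein
module of every oriented 3-manifold. For a closed manifold and a generic
parameter this module has finite dimension. Ben-Zvi, Gunningham, Jordan and
Safronov conjectured that the dimension does not change when $G$ is replaced
by its Langlands dual.

We prove this for all semisimple groups and all closed oriented 3-manifolds.
The skein algebras of a Heegaard surface for the two groups act on one space of
distributions. This bimodule turns the skein module of a handlebody for one
group into its skein module for the other.
\end{abstract}

\section{Introduction}

A skein module consists of linear combinations of links, or graphs, in a
3-manifold modulo local relations. Przytycki \cite{Pr} used the $q$-homotopy
skein module to illustrate what he expected of the whole theory. For a
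thickened surface the module is an algebra, and the algebra quantizes a Poisson
algebra of curves. He ended with the hope of extracting invariants of
3-manifolds from such modules.

The skein modules of quantum groups provide such an invariant. Gunningham,
Jordan and Safronov \cite{GJS} proved that the $G$-skein module of a closed
3-manifold has finite dimension when the parameter is generic. Together with
Ben-Zvi they conjectured that this dimension is the same for $G$ and for the
Langlands dual group $G^\vee$ \cite[Conjecture 1.1]{Jo}. The confirmations in
\cite{Jo} concern groups of type $A$ and special manifolds, such as the
3-torus, for which both dimensions can be computed; compare \cite{GJV}. We prove
the conjecture in general (Theorem \ref{main}), without computing either
dimension.

The argument is built on quantization. In Sections 3--5 we embed the skein
algebras of a surface for $G$ and $G^\vee$ in quantum tori whose lattices are
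dual to one another. In Section 6 we let both act on one space of
distributions, and show that it does not depend on the tori. In Section 7 we
tensor this bimodule with the module of a handlebody. The theorem follows, in
Section 8, by computing a triple tensor product in two ways.

Several ingredients have well known sources. The simultaneous use of $q$ and
its modular transform is due to Faddeev \cite{Fa}. The space of smooth vectors
comes from Fock and Goncharov \cite{FG2}; its relation to dual groups appears
in \cite{Ip,GS}. Our coordinates, and the moves between them, are skein
theoretic versions of those in \cite{FG1,BZ,GS,SW}. For $SL_2$ and $SL_n$ such
coordinates on skein algebras were constructed in \cite{Mu,LY,JLSS,CHW}.
Garoufalidis and Wheeler \cite{GW} studied the modularity of $q$-holonomic
modules, and Park \cite{Pa} proposed that a modular cocycle should realize the
duality of skein modules. The use of distributions as a bimodule is modelled on
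Kashiwara's conjugation of $D$-modules \cite{Ka}.

\section{Definitions}

Let $G$ be a connected complex semisimple group and $\tilde G$ its universal
cover. Place the simple roots $\alpha_1,\dots,\alpha_r$ in a Euclidean space
$\mathfrak h$ so that $(\alpha_i,\alpha_i)=2b_i^2$ with $b_i^2\in\sqrt2\,\Q$.
Let $Q\subset X\subset P$ be the root lattice, the character lattice of $G$ and
the weight lattice, and let $\varpi_i$ be the fundamental weights. Let $w_0$ be
the longest element of the Weyl group and $\ell$ its length. Put
$\lambda^*=-w_0\lambda$, $u^*=w_0uw_0$ and $\alpha_{i^*}=\alpha_i^*$.

The group $G^\vee$ has simple roots $\alpha_i/b_i^2$ and fundamental weights
$\varpi_i/b_i^2$ in the same space, and its character lattice is dual to $X$.
So duality replaces $b_i$ by $1/b_i$. All our constructions apply to both
groups, and we mark those for $G^\vee$ by $\vee$.

We use the quantum group $U_q$ in which $K_\mu$ acts on weight $\lambda$ by
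$e^{\pi\ii(\lambda,\mu)}$, so that $q_i=e^{\pi\ii b_i^2}$. Everything is
defined over $\Q(t)$, where $t=e^{\pi\ii\sqrt2/D}$ and $D$ is sufficiently
divisible. By the Gelfond--Schneider theorem $t$ is transcendental. Hence we
compute generic dimensions, and we may treat $t$ as a variable. We write
$x\doteq y$ if $x=\pm t^my$ for some $m\in\Z$.

\begin{definition}
The skein module $\cS_G(M)$ is spanned over $\C$ by ribbon graphs in $M$,
colored by finite dimensional $U_q$-modules with weights in $X$, modulo the
relations which hold in a ball.\footnote{We multiply the usual ribbon twist by
the central element $(2\rho^\vee)(-1)$. For $SL_2$ this gives the Kauffman
bracket. A spin structure on $M$ identifies the modules for the two
conventions, as in \cite{Ba}.}
\end{definition}

\begin{theorem}\label{main}
For every connected semisimple group $G$ and every closed oriented 3-manifold
$M$,
$$\dim\cS_G(M)=\dim\cS_{G^\vee}(M).$$
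\end{theorem}

\begin{example}
The theorem applies to $SL_N/\mu_k$ and $SL_N/\mu_{N/k}$, to $Spin(2n+1)$ and
$PSp(2n)$, and to the two forms of $E_6$ and of $E_7$. For $N=2$ it compares
framed links modulo the Kauffman bracket with trivalent ribbon graphs modulo
the $PGL_2$ relations.
\end{example}

A {\it gate} of an oriented surface $\Sigma$ is a marked interval in its
boundary. The {\it stated}, or internal, skein algebra $\cA(\Sigma)$ is spanned
by $\tilde G$-colored ribbon graphs in $\Sigma\times I$ which may end at the
gates. Each gate carries a {\it state}, a vector in the tensor product of the
colors ending there. A coupon next to a gate may be removed and applied to the
state. We multiply by stacking graphs and tensoring states. The algebra is
graded by the weights of the states and by $H_1(\Sigma,\mathrm{gates};P/Q)$.

Let $F$ have genus $g\ge2$, one boundary component and one gate. Put
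$\cA=\cA(F)$ and $n=g\dim G$. A handlebody $H$ bounded by the union of $F$ and
a disk can be attached below or above $F\times I$. Its stated skeins then form
a left module $N(H)$ or a right module $\bar N(H)$. These modules, and $\cA$,
have weights in $Q$. We need the following results of \cite{GJS}; see also
\cite{BBJ}.
\begin{enumerate}
\item[(A)] $\cA$ is a braided tensor product of $g$ algebras, one for each
handle. Each is generated by the entries of the invertible holonomy matrices
$A,B$ of two loops, taken in all representations, and
\begin{equation}\label{double}
R_{21}B_1R_{12}A_2=A_2R_{21}B_1R_{21}^{-1}.
\end{equation}
The entries of $B$ generate the reflection equation algebra $\cR$. Choose the
$B$-loops to be meridians of $H$. Then $N(H)$ and $\bar N(H)$ are induced from
the characters of the $g$ copies of $\cR$ given by the meridian disks. They are
generated by the empty skein $\emptyset$.
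\item[(B)] Over the local ring at $t=1$, the algebra and the modules are free.
They specialize to the coordinate rings of $\tilde G^{2g}$ and $\tilde G^g$. In
particular $\cA$ is a domain. It has polynomial growth, so it has a skew field
of fractions.
\item[(C)] The parts $\cA_G$, $N_G$, $\bar N_G$ of degree in
$H_1(\,\cdot\,;X/Q)$ are the corresponding objects for $G$, and the modules
are again generated by $\emptyset$. For a Heegaard splitting $M=H_1\cup H_2$,
$$\cS_G(M)\cong\bar N_G(H_1)\otimes_{\cA_G}N_G(H_2).$$
\end{enumerate}

\begin{remark}
If $G$ has several simple factors, the form on $\mathfrak h$ can be rescaled on
each of them. This does not affect the dimension. Indeed, by (C), $\cS_G(M)$ is
obtained from the tensor product over the factors of the spaces
$\bar N\otimes_{\cA_\ad}N$ by taking a homogeneous part and the coinvariants
of a finite group.
\end{remark}

\section{Elementary properties of stated skein algebras}

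Let $V_\lambda$ be the simple module with highest vector $v_1^\lambda$. Let
$v_u^\lambda$ be its extremal vector of weight $u\lambda$, obtained by applying
divided powers. We write $u\le u'$ if a reduced word of $u'$ begins with one of
$u$.

\begin{lemma}\label{ext}
\begin{enumerate}
\item[(a)] $v_u^\lambda\otimes v_u^\mu$ is the vector $v_u^{\lambda+\mu}$ of the
summand $V_{\lambda+\mu}$. If $u\le u'$ and $\beta$ is a positive root, then
$E_\beta\otimes F_\beta$ kills $v_u^\lambda\otimes v_{u'}^\mu$.
\item[(b)] $v_1^\mu\otimes v_{w_0}^{\mu'}$ generates $V_\mu\otimes V_{\mu'}$.
A given vector of weight $\nu$ in a finite dimensional module is its image
under a morphism, if $\mu+w_0\mu'=\nu$ and $\mu$ is sufficiently dominant.
\item[(c)] A morphism $a:V_\mu\otimes V_{\mu'}\to V_\lambda$ satisfies
$a(v_1\otimes v_{w_0})\doteq v_u$ if and only if
$a(v_{w_0}\otimes v_1)\doteq v_{w_0u}$.
\item[(d)] If $u\le us_i$, then a product of divided powers takes
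$v_1^\lambda\otimes v_{s_i}^\mu$ to $v_u^\lambda\otimes v_{us_i}^\mu$. These
vectors lie in the sum of the summands $V_{\lambda+\mu-m\alpha_i}$, each of
which has multiplicity at most one.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim is clear. If $u^{-1}\beta>0$, then $u\lambda+\beta$ is not
a weight. Otherwise $u'^{-1}\beta<0$, and $u'\mu-\beta$ is not a weight.

(b) See \cite[23.3]{Lu}.

(c) Lusztig's operator $T_{w_0}$ commutes with $a$ and permutes extremal
vectors up to $\doteq$. By \cite[5.3.4]{Lu}, applied along a reduced word, it
takes one of the two tensors to the other.

(d) Build $u$ by left multiplication. Before multiplying by $s_j$, both factors
are killed by $E_j$, and we apply the top divided power of $F_j$. The last
claim is the Clebsch--Gordan rule for $U_{q_i}(sl_2)$.
\end{proof}

A skein has {\it type} $u$ at a gate if its state there is some $v_u^\lambda$.
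Let $\cM(\Sigma)$ be the subalgebra spanned by skeins of type $1$ at all gates.
By (a), changing the type at a gate respects products. An oriented arc $c$
between gates, colored by $V_\lambda$, gives $c^\lambda\in\cM(\Sigma)$, with
weights $\lambda,\lambda^*$ at its ends. Here we normalize the pairing as in
(b). Then $c^\lambda c^\mu\doteq c^{\lambda+\mu}$, and reversing $c$ replaces
$\lambda$ by $\lambda^*$, up to $\doteq$.

Consecutive gates can be {\it merged}, by tensoring their states. Call this
linear map $j$.

\begin{lemma}\label{merge}
Let $x,x'$ have type $u_m$ and weights $\nu_m,\nu'_m$ at the $m$th of the merged
gates, where $u_1\le u_2\le\cdots$. Then
$$j(x)j(x')=e^{\pi\ii\sum_{m>m'}(\nu_m,\nu'_{m'})}j(xx').$$
\end{lemma}
\begin{proof}
The two sides differ by one crossing for each pair $m>m'$. By Lemma
\ref{ext}(a) and the product formula for the $R$-matrix \cite{KR}, only its
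Cartan part acts on the states.\footnote{This fixes our conventions. If
necessary, we reverse the orientation of all 3-manifolds and the choice of
positive roots. Neither affects dimensions.}
\end{proof}

\begin{lemma}\label{frame}
Let $c$ be a boundary arc joining consecutive gates. Give them types $1,w_0$
and merge them. For any $\mu,\mu'\in P$ this identifies the part of
$\cM(\Sigma)[c^{-1}]$ of weights $\mu,\mu'$ with the space of skeins having an
arbitrary state of weight $\mu+w_0\mu'$ at the new gate, and type $1$ elsewhere.
On the sum of the parts with $\mu'=0$ it is an algebra isomorphism.
\end{lemma}
\begin{proof}
The elements $c^\lambda$ are normal, and they become scalars $\doteq1$. The two
assertions of Lemma \ref{ext}(b) give injectivity and surjectivity. For
products use Lemma \ref{merge}.
\end{proof}

\begin{lemma}\label{cut}
Let $c$ be a simple arc between gates and $x\in\cM(\Sigma)$. For sufficiently
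dominant $\lambda$, the element $c^\lambda x$ is obtained by merging gates from
an element of $\cM$ of the surface cut along $c$.
\end{lemma}
\begin{proof}
We may assume that $x$ crosses $c$ once, with color $V$. The crossing belongs
to $\Hom(V_\lambda\otimes V\otimes V_{\lambda^*}\otimes V^*,\C)$. We claim that
this space is spanned by pairs of tripods, one on each side of $c$, whose legs
along $c$ are joined by the inclusions of highest summands. It suffices to
check this at $t=1$. Evaluation on $v_1^\lambda$ and $v_{w_0}^{\lambda^*}$
embeds the space in the functionals of weight zero on $V\otimes V^*$. By Lemma
\ref{ext}(b), pairs of tripods give all products of two functionals of opposite
weights.
\end{proof}

\section{The case of $F\times I$}

Split the gate of $F$ into two gates $p_+,p_-$, joined by a boundary arc $m$.
Let $m'$ be the other boundary arc from $p_+$ to $p_-$. Write $\cM=\cM(F)$. By
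Lemma \ref{frame}, $\cA$ is the part of $\cM[m^{-1}]$ of weight zero at $p_-$.
Thus $\cM$ is also an Ore domain, and we work in its skew field.

Let $\Pi$ be a quadrilateral with gates $0,1,2,3$ at its corners. Call the
sides $01$ and $23$ its {\it bases}. Give them reduced words of $w_0$, with
initial segments $u_0,\dots,u_\ell$ and $u'_0,\dots,u'_\ell$. Let $\tilde\Pi$
be a polygon with gates $a_0,\dots,a_\ell,a'_0,\dots,a'_\ell$. Give $a_k$ type
$u_k$ and $a'_k$ type $u'_k$, merge each of the two groups, and apply Lemma
\ref{frame} backwards with $\mu'=0$. We get a map
$$\phi:\cM(\tilde\Pi)\to\cM(\Pi)[\mathrm{bases}^{-1}],$$
which is multiplicative on homogeneous elements up to powers of $t$. Let
$x_{k,l}^\lambda$ be the image of the arc from $a_k$ to $a'_l$ colored by
$V_\lambda$.

A {\it path} goes from $(0,\ell)$ to $(\ell,0)$, and each step increases $k$ or
decreases $l$ by one. A step through the letter $i$ of the first word, or $i^*$
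of the second, has {\it color} $i$. It does not change $x^\lambda_{k,l}$ if
$s_i\lambda=\lambda$. At the four corners of the grid, $x^\lambda_{k,l}$ is a
side or a diagonal of $\Pi$ times a monomial in the bases.

We regard a triangle as a quadrilateral with the gates $3$ and $0$ merged. In
this case we require $u'_k=u_k^*$, and a path goes from any point $(k,k)$ to
$(\ell,0)$. An element of weights $\lambda_0,\lambda_1,\lambda_2$ has {\it
depth} $\lambda_1^*+\lambda_2^*-\lambda_0$. The bases have depth zero. Let
$\beta_k=u_{k-1}\alpha_{i_k}$, where $i_k$ is the $k$th letter of the first
word.

\begin{lemma}\label{corner}
Consider a triangle with inverted bases.
\begin{enumerate}
\item[(a)] If the depth is zero or a simple root, the space of elements of
given weights has dimension at most one.
\item[(b)] The image under $\phi$ of a homogeneous skein ending only at
$a_0,a_k,a'_k$ is a scalar times a monomial in the bases. For
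$x_{k,k}^\lambda$ the scalar is $\doteq1$.
\item[(c)] The element $x_{k,k-1}^{\varpi_{i_k}}$ has depth $\beta_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
To a morphism $\Psi:V_{\lambda_2}\otimes V_{\lambda_0}\otimes V_{\lambda_1}\to\C$
associate the functional $f(E)=\Psi(v_{w_0}\otimes v_1\otimes Ev_{w_0})$ on
$U_q^+$. It is supported in the weight equal to the depth. Since the middle
vector is highest, a homogeneous element of $U_q^+$ can be moved between the
outer factors, keeping its weight. Hence $f$ determines $\Psi$, which gives
(a).

Let $\psi$ end at $a'_l,a_0,a_k$. A high power of the bases times $\phi(\psi)$
is $\psi$ composed with two morphisms from Lemma \ref{ext}(b). By Lemma
\ref{ext}(c), its functional is
$$f(E)\doteq\psi(v_{u_lw_0}\otimes v_1\otimes Ev_{u_k}).$$
Counting weights gives (c). Now let $l=k$, and let
$E=E_{\beta_1}^{m_1}\cdots E_{\beta_\ell}^{m_\ell}\ne1$ be a
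Poincar\'e--Birkhoff--Witt monomial. If its last factor has index greater than
$k$, then $Ev_{u_k}=0$. Otherwise its first factor has weight $\beta_j$ with
$j\le k$. Move it to $v_{u_kw_0}$, which it kills because
$(u_kw_0)^{-1}\beta_j>0$. So $f=0$ unless the depth is zero. For
$x^\lambda_{k,k}$, the value $f(1)$ is the pairing of opposite extremal vectors,
which is $\doteq1$.
\end{proof}

\begin{definition}
A {\it seed} is a decomposition of $F$ into triangles and quadrilaterals with
corners at $p_\pm$, together with bases, words and a path for each polygon. Its
{\it variables} are the elements $c^{\varpi_i}$ for the edges $c$ of the
decomposition, and one {\it inner} variable $x_{k,l}^{\varpi_i}$ for each part
of a path between two consecutive steps of color $i$. A {\it monomial} is a
product of integer powers of the variables.
\end{definition}

By Lemma \ref{corner}(b), all $x^\lambda_{k,l}$ along the paths are monomials up
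to $\doteq$. The variables commute up to powers of $t$, because they come from
disjoint arcs. An inner variable times a high power of the bases lies in $\cM$.

We use the following classical facts \cite{FG1}. At $t=1$, $\cM$ is the ring of
functions on the space of twisted decorated local systems on $F$. This space
has a connected {\it positive locus} of real points, invariant under mapping
classes, on which all configurations of flags are positive. For a positive
quadruple of flags, the frames of the two bases differ by a totally positive
element, up to the maximal torus on both sides. For a triple they differ by a
totally positive unipotent element. The $x^\lambda_{k,l}$ are, up to invertible
factors, generalized minors of this element, and those occurring on our paths
are positive. So no variable vanishes on the positive locus.

Two paths which differ by going around one cell have the same variables if the
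two steps have different colors. If both have color $i$, one variable $x$ is
replaced by another one, $x'$. We call this an {\it exchange}.

\begin{lemma}\label{exchange}
Let $c,c'$ be the corners of the cell common to both paths. Then
$$xx'=M_1+M_2,\qquad M_1\doteq x_c^{\varpi_i}x_{c'}^{\varpi_i},\qquad
M_2\doteq x_c^{2\varpi_i-\alpha_i}.$$
The monomial $Y=M_1^{-1}M_2$ has weight and homology class zero, and is positive
on the positive locus. It commutes with all variables except $x$, and
$xY=q_i^{\pm2}Yx$.
\end{lemma}
\begin{proof}
The cell involves two consecutive gates on each base. Up to $\doteq$, the
products $xx'$, $x'x$ and $M_1$ are the images of the braiding, its inverse and
the identity of $V_{\varpi_i}\otimes V_{\varpi_i}$, placed between these two
pairs. By Lemma \ref{ext}(d) only the summands of highest weights $2\varpi_i$
and $2\varpi_i-\alpha_i$ contribute. On them, as for $sl_2$, the braiding and
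its inverse are $\doteq1-q_i^{\mp1}\iota\pi$. Here $\pi$ maps onto
$V_{2\varpi_i-\alpha_i}$ and takes $v_1\otimes v_{s_i}$ to a vector
$\doteq v_1$, and the transpose of $\iota$ has the same property. By Lemma
\ref{ext}(d), $\pi(v_u\otimes v_{us_i})\doteq v_u$. So $\iota\pi$ has image
$\doteq x_c^{2\varpi_i-\alpha_i}$, and
$$xx'=M_1+M_2,\qquad x'x\doteq M_1+q_i^{\pm2}M_2.$$
At $t=1$ this is the identity for minors of \cite[Theorem 1.17]{FZ}, whose two
terms are positive on totally positive elements.

These relations hold already in the disk with two gates, where $M_1$ and $M_2$
are linearly independent. Thus $x(x'x)=(xx')x$ gives $xY=q_i^{\pm2}Yx$. The
other variables of the path commute with $xx'$ up to a scalar, so they commute
with $Y$. As $Y$ has weight zero at each gate, Lemma \ref{merge} shows that
these relations survive in $F$, and that $Y$ commutes with the remaining
variables.
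\end{proof}

\begin{lemma}\label{laurent}
For each seed, $\cM$ is contained in the span of its monomials.
\end{lemma}
\begin{proof}
Lemma \ref{cut} reduces the claim to one polygon $\Pi$. View its elements as
skeins in $\tilde\Pi$, and apply Lemma \ref{cut} again along the arcs of the
path. The pieces are a triangle for each step and, if $\Pi$ is a triangle, the
corner treated in Lemma \ref{corner}(b).

Let $\psi$ be a tripod in the triangle of a step, with weights $\lambda,\mu$ at
the two consecutive gates, which differ by the letter $i$. By Lemma
\ref{ext}(d), $\phi(\psi)=0$ unless the third weight is
$(\lambda+\mu-j\alpha_i)^*$ for some $j\ge0$. In that case tripods of the given
weights form a space of dimension at most one. The tripod $\pi$ of the previous
proof has $j=1$, and $\phi(\pi)$ is a monomial. After multiplying $\psi$ and
$\pi^j$ by suitable arcs on the two other sides of the triangle, they have the
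same weights and are therefore proportional. So $\phi(\psi)$ is a multiple of a
monomial.
\end{proof}

Next we remove the signs and the powers of $t$. The bar involution of $U_q$,
with the quasi-$R$-matrix \cite{Lu}, gives a monoidal equivalence which inverts
$t$, the braiding and the twist. Combine it with the reflection of $I$. After
rescaling each weight space by a power of $t$, we get an anti-automorphism of
$\cM$ which inverts $t$ and is the identity at $t=1$. It fixes extremal vectors
and one of the two tensors in Lemma \ref{ext}(c). Up to powers of the bases, a
variable is a graph without crossings built from the morphisms of that lemma.
Hence each variable is fixed up to a power of $t$.

Enlarge $D$ if necessary. Then the monomial with exponent vector $v$ has a
unique multiple $x^v$, by a factor $\pm t^m$, which is bar invariant and
positive on the positive locus. Mapping classes preserve this normalization. We
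have
\begin{equation}\label{torus}
x^vx^w=e^{\pi\ii\omega(v,w)}x^{v+w}
\end{equation}
for a skew form $\omega$ with values in $\sqrt2\,\Q$. An exchange becomes
\begin{equation}\label{mutation}
x'=x^v+x^{v+y}.
\end{equation}
Indeed, bar invariance excludes powers of $t$ in the two coefficients, and
positivity excludes signs. We order the two terms so that $xx^y=q_i^2x^yx$.

Besides exchanges we allow the following changes of a seed, which preserve the
group of monomials:
\begin{enumerate}
\item[(i)] moving a path across a cell with two different colors;
\item[(ii)] replacing the first step $(k,k)\to(k+1,k)$ in a triangle by
$(k+1,k+1)\to(k+1,k)$;
\item[(iii)] changing the unused base of a triangle whose path is straight;
\item[(iv)] splitting a quadrilateral whose path passes through $(0,0)$ or
$(\ell,\ell)$ into two triangles, or the reverse.
\end{enumerate}

Fix a reduced word $\mathbf i$ of $w_0$. A triangulation of $F$ has $4g$
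triangles. Consider those with straight paths in which $2g$ triangles use
$\mathbf i$ or $\mathbf i^*$, and $2g$ use the reverse of one of these words.
All such seeds are connected by our moves. To see this, pass from one straight
path of a triangle to the other. This rotates the base and applies $*$ to the
word, so three rotations just apply $*$. After rotations any interior edge can
be flipped, and flips connect all triangulations. Finally, flipping with one
pair of opposite bases and back with the other pair interchanges the classes of
the words in two adjacent triangles. From now on we use only seeds connected to
these. Mapping classes preserve this family.

\section{Dual lattices}

A seed defines variables for both groups. Consider the real vector space with
the variables of $G$ as a basis. Identify each variable of $G^\vee$ with
$b_i^{-2}$ times the corresponding basis vector, where $i$ is its color. Then
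the exponents of $c^\lambda$ and $x^\lambda_{k,l}$ are linear functions of
$\lambda\in\mathfrak h$, the same for both groups. The weights at $p_\pm$ are
also given by the same linear maps.

Let $V$ be the subspace of weight zero at $p_-$, and let $\nu:V\to\mathfrak h$
be the weight at $p_+$. Let $\Gamma,\Gamma^\vee\subset V$ be the two lattices of
exponents. As a basis of $\Gamma$ we take the variables other than the
$m^{\varpi_i}$, corrected by powers of $m$. There are $6gr+4g(\ell-r)=2n$ of
them. Let $\Gamma_G$ consist of the vectors with class in $H_1(F;X/Q)$, and
define $\Gamma_\ad$ and $\Gamma^\vee_{G^\vee}$ similarly.

In (\ref{mutation}), the exponents of $x$, $x^v$ and $x^y$ for $G^\vee$ are those
for $G$ divided by $b_i^2$. Identify the spaces of the two seeds by sending the
exponent of $x'$ to $v$. By Lemma \ref{exchange} this preserves $\omega$, both
lattices and the gradings.

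\begin{theorem}\label{dual}
The two groups define the same form $\omega$ on $V$, and it is nondegenerate.
The lattices $\Gamma_G$ and $\Gamma^\vee_{G^\vee}$ are dual with respect to
$$\langle v,v'\rangle=\omega(v,v')+\tfrac12(\nu(v),\nu(v')).$$
\end{theorem}
\begin{proof}
Define $\langle\ ,\ \rangle$ for any number of gates by summing the second term
over the gates. It is zero for two disjoint arcs without common gates. Our
variables arise from such arcs by changing types, merging gates and undoing a
merging. A change of type does not affect the pairing. By Lemma \ref{merge}, a
merging adds $\sum_{m>m'}(\nu_m,\nu'_{m'})$. The resulting formula involves only
$\mathfrak h$ and the Weyl group, so it is the same for both groups.

Now take one arc for each group. Their classes, with coefficients in $P/Q$ and
$P^\vee/Q^\vee$, have an intersection number in $\Q/\Z$, defined by pushing the
ends of one arc along the boundary. With a suitable sign, it changes under
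merging by the same sum. Therefore
\begin{equation}\label{int}
\langle v,v'\rangle\equiv[v]\cdot[v']\pmod\Z
\qquad(v\in\Gamma,\ v'\in\Gamma^\vee).
\end{equation}

We claim that $\Gamma^\vee_\ad\to\Hom(\Gamma,\Z)$ is onto. At an exchange, the
vector $y/b_i^2\in\Gamma^\vee_\ad$ represents the coordinate functional of $x$.
The exchange changes the other coordinate functionals by multiples of this one.
During a flip each inner position of the quadrilateral is exchanged at least
once, and the preliminary rotations change only variables inside it. So we can
represent every functional which vanishes on the variables outside the interior
of that quadrilateral. Using all interior edges of a triangulation, we represent
every functional which vanishes on the exponents $\kappa(\lambda)$ of
$(m')^\lambda(m^\lambda)^{-1}$.

The arcs $m,m'$ are the two extreme ones at $p_+$, so Lemma \ref{merge} gives
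$\langle\kappa(\lambda),v'\rangle=\pm(\lambda,\nu(v'))$. The algebra
$\cA^\vee_\ad$ has elements of every weight in $Q^\vee$. By Lemma \ref{laurent},
so does $\Gamma^\vee_\ad$. This proves the claim. As $y$ and $\kappa(\lambda)$
have weight zero, the same argument shows that $\omega$ is nondegenerate.

Thus $\Gamma$ is dual to $\Gamma^\vee_\ad$, and symmetrically $\Gamma_\ad$ is
dual to $\Gamma^\vee$. The classes of the edges generate the homology groups,
and $H_1(F;X/Q)$ and $H_1(F;X^\vee/Q^\vee)$ are each other's annihilators. The
general case now follows from (\ref{int}).
\end{proof}

Let $T$ be the quantum torus with basis $x^v$, $v\in\Gamma_G$, and product
(\ref{torus}). It is simple, so it embeds in the skew field, and
$\cA_G\subset T$ by Lemma \ref{laurent}. Take the product of all variables and
a high power of all edges, corrected by a power of $m$. A suitable power $z$ of
it lies in $\cA_G$, and $z^jx^v\in\cA_G$ for each $v\in\Gamma_G$ and large $j$.
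Thus $T=\cA_G[z^{-1}]$. Likewise $T^\vee=\cA^\vee_{G^\vee}[(z^\vee)^{-1}]$, and
we can take $z,z^\vee$ with exponents on the same ray of $V$.

\section{A bimodule}

Let $\cH=L^2(\mathbb R^n)$ be the Schr\"odinger representation of $(V,\omega)$.
Each $v\in V$ gives a self-adjoint operator $\hat v$, and the operators
$x^v=\exp(2\pi\hat v)$ satisfy (\ref{torus}). Their common domain $\Omega$ is
the Fr\'echet space of entire functions which decay faster than any exponential
on every tube $|\mathrm{Im}\,u|\le C$. They also act on its continuous antidual
$\Omega'\supset\cH$. The operator $x^w$ shifts $\hat v$ by $\ii\omega(w,v)$.

Let $\cB$ be the tensor product of $\cA_G$ and $\cA^\vee_{G^\vee}$ in which
elements of weights $\nu,\nu'$ commute up to $(-1)^{(\nu,\nu')}$. By Theorem
\ref{dual}, a seed $s$ defines an action of $\cB$ on $\Omega'$. Put
$$\cH_s^\infty=\{f\in\cH:\cB f\subset\cH\},$$
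with the seminorms $\|\alpha f\|$, $\alpha\in\cB$. Its continuous dual $\cD_s$
is a right $\cB$-module.

\begin{theorem}\label{invariance}
Up to isomorphism, $\cD=\cD_s$ does not depend on $s$. In particular it is
isomorphic to its twist by any mapping class of $F$.
\end{theorem}
\begin{proof}
It suffices to treat an exchange of color $i$ from $s$ to $s'$. Put $b=b_i$.
Choose symplectic coordinates in which $x^y=e^{2\pi bu}$, where $u$ is the first
coordinate, and $x$ is the shift $u\mapsto u+\ii b$. The operator $x^v$ of
(\ref{mutation}) is the shift by $-\ii b$ times an operator $x^w$ commuting with
$u$. If $\sigma$ denotes the shift by $\ii b$, then
\begin{align*}
x&=\sigma, & x'&=x^v(1+e^{\pi\ii b^2}e^{2\pi bu}) &&\text{in }s,\\
x&=\sigma(1+e^{-\pi\ii b^2}e^{2\pi bu}), & x'&=x^v &&\text{in }s'.
\end{align*}
The other variables commute with $u$ and act in the same way in both seeds. For
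$G^\vee$ the formulas hold with $1/b$ in place of $b$.

Let $\Phi$ be Faddeev's function \cite{Fa,FG2}. It has modulus one on the real
line, and
$$\Phi(u-\ii b^{\pm1}/2)=(1+e^{2\pi b^{\pm1}u})\,\Phi(u+\ii b^{\pm1}/2).$$
Its poles form the set
$C=\{\ii(j+\frac12)b+\ii(k+\frac12)/b:j,k\ge0\}$ and its zeros form $-C$. All
are simple, since $b^2$ is irrational. Both $\Phi$ and $1/\Phi$ grow at most
exponentially at the ends of horizontal strips. Let $\cE_\pm$ be the space of
meromorphic functions with this growth and at most simple poles in $\pm C$.
Then $\Phi\cE_-=\cE_+$.

For a distribution $f$, let $f_\xi$ be its pairing with a test function $\xi$ in
the remaining $n-1$ coordinates. These slices determine $f$. We claim that
$f_\xi\in\cE_-$ for $f\in\cH_s^\infty$.

For arbitrarily large $j$, the algebra $\cA_G$ contains $x^j$ and $(x')^j$
multiplied by monomials which commute with $u$. Such monomials permute the
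test functions $\xi$ and multiply by exponentials in $u$. Put
$$p_j(u)=\prod_{k=1}^j\bigl(1+e^{(2k-1)\pi\ii b^2}e^{2\pi bu}\bigr).$$
It follows that the shifts of $p_jf_\xi$ by $\ii jb$ and $-\ii jb$ belong to
$e^{c|u|}L^2$ for some $c$. Multiply by $e^{-(u-a)^2}$, $a\in\mathbb R$, and
apply the Paley--Wiener theorem. We see that $p_jf_\xi$ is holomorphic, of
exponential growth, inside $|\mathrm{Im}\,u|<jb$. In the same way $f_\xi$ is
holomorphic in the upper half plane. So $f_\xi$ is meromorphic, with simple
poles of the form $-\ii(j+\frac12)b-\ii(k+\frac12)/b$, where $j\ge0$ and
$k\in\Z$. The argument for $G^\vee$ gives $k\ge0$, as $b^2$ is irrational. This
proves the claim.

Consider distributions with all slices in $\cE_-$. The operators $x,x'$ of $s$,
for either group, preserve this class and act by the pointwise formulas. Indeed,
shifting the contour upwards meets no poles, and before shifting downwards the
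binomial cancels all the poles which would be crossed. The same holds for $s'$
and $\cE_+$. By the functional equation, multiplication by $\Phi$ intertwines
the pointwise formulas.

Grade the tori by the eigenvalues of conjugation by $x^y$. This shows that
their intersection for $s$ and $s'$ is generated by $x,x'$ and the monomials in
the other variables. By Lemma \ref{laurent} it contains $\cA$. Hence, for
$f\in\cH_s^\infty$ and $\alpha\in\cB$, the distribution $\alpha(\Phi f)$ computed
in $s'$ has the same slices as $\Phi\cdot(\alpha f)\in\cH$. So the unitary
operator $\Phi$ maps $\cH_s^\infty$ to $\cH_{s'}^\infty$ and commutes with
$\cB$. The symmetric argument applies to $\Phi^{-1}$.
\end{proof}

\begin{lemma}\label{local}
Let $z=x^v\in\cA_G$ and $z^\vee=x^{cv}\in\cA^\vee_{G^\vee}$, $c>0$, be monomials
of one seed. Their powers form Ore sets, and
$\cD[z^{-1}]=\cD[(z^\vee)^{-1}]$. If the two localized algebras are $T$ and
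$T^\vee$, this module is the continuous dual $\Omega^*$.
\end{lemma}
\begin{proof}
Conjugation by $z$ is diagonalizable on $T$. So every $\alpha\in\cA_G$ satisfies
a relation
\begin{equation}\label{ore}
\sum_{j=0}^dc_jz^j\alpha z^{d-j}=0,\qquad c_0c_d\ne0.
\end{equation}
This gives the Ore property, and shows that $\cA_G[z^{-1}]$ is spanned by
eigenvectors of the conjugation. The same holds for $z^\vee$. Let $\cB_z$ be
generated by the two localizations, and define $\cH_z^\infty$ and $\cD_z$ using
$\cB_z$. The algebra $\cB_z$ is spanned by operators $\alpha$ which shift
$\hat v$ by a constant $\ii\tau$. For each of them $\alpha_0=x^{Cv}\alpha$ comes
from $\cB$ for some $C$. For $f\in\cH_s^\infty$ and $\epsilon\ge0$ put
$f_\epsilon=e^{-\epsilon\hat v^2}x^{av}f$. Then
$$\alpha f_\epsilon=e^{2\pi\ii a\tau}e^{-\epsilon(\hat v+\ii\tau)^2}
x^{(a-C)v}\alpha_0f.$$
If $\epsilon>0$, this shows that $f_\epsilon\in\cH_z^\infty$. If $a\ge C$, then
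$x^{(a-C)v}\le1+z^j$ for some $j$. Hence $\alpha f_0$ lies in $\cH$, depends
continuously on $f$, and is the limit of $\alpha f_\epsilon$ as $\epsilon\to0$.

A continuous functional $d$ on either space is bounded by finitely many
seminorms $\|\alpha f\|$ of this kind. Choose $a$ larger than all their
constants $C$, and such that $x^{av}$ is a power of $z$. If $d\in\cD_z$, the
Hahn--Banach theorem writes $d(f)$ as a finite sum of inner products with the
vectors $\alpha f$. Thus $d\,x^{av}$ extends to $\cH_s^\infty$. If $d\in\cD$
vanishes on $\cH_z^\infty$, then $d(x^{av}f)=\lim d(f_\epsilon)=0$. Therefore
$\cD_z=\cD[z^{-1}]$, and the same proof applies to $z^\vee$. In the last case of
the lemma $\cH_z^\infty=\Omega$, because $\Gamma_G$ spans $V$.
\end{proof}

Let $N$ be a left $\cA_G$-module graded by $Q$. Then $\cD\otimes_{\cA_G}N$ is a
right $\cA^\vee_{G^\vee}$-module, with
$(d\otimes f)\alpha=(-1)^{(\nu(f),\nu(\alpha))}d\alpha\otimes f$. Using graded
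resolutions, so are the groups $\Tor_j^{\cA_G}(\cD,N)$. Flatness of localization
and Lemma \ref{local} give
\begin{equation}\label{transfer}
\Tor_j^{\cA_G}(\cD,N)[(z^\vee)^{-1}]
=\Tor_j^{\cA_G[z^{-1}]}(\cD[z^{-1}],N[z^{-1}]).
\end{equation}

\begin{lemma}\label{koszul}
Let $\Lambda\subset\Gamma_G$ be an isotropic direct summand of rank $n$ and
weight zero, and let $\chi$ be a character of $\Lambda$. Then
$N_\chi=T\otimes_{\C[\Lambda]}\chi$ is a simple $T$-module. The group
$\Tor_j^T(\Omega^*,N_\chi)$ is zero for $j\ne n$, and is a simple
$T^\vee$-module for $j=n$.
\end{lemma}
\begin{proof}
The module $N_\chi$ has a basis indexed by $\Gamma_G/\Lambda$. It consists of
eigenvectors of $\Lambda$ with distinct characters, and $T$ permutes their lines
transitively. So $N_\chi$ is simple.

Take a basis $v_j$ of $\Lambda$, and coordinates $u_j=\hat v_j$. The Tor groups
are computed by the dual of the Koszul complex of the functions
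$h_j=e^{2\pi u_j}-\chi(v_j)$ on $\Omega$. Their common zeros form a coset $\Xi$
of $\ii\Z^n$.

In one variable, with values in any Fr\'echet space, a test function vanishing
at the zeros of $h$ is divisible by $h$. Moreover, arbitrary values can be
prescribed at these zeros $\xi$. For this, sum multiples of
$$\frac{h(u)}{u-\xi}\,e^{-(u-\xi)^2}e^{\mp\ii c_\xi(u-\xi)},$$
where $\pm$ is the sign of $\mathrm{Im}\,\xi$ and the $c_\xi$ grow fast enough.
By induction the $h_j$ form a regular sequence, with quotient $\C^\Xi$. Duality
preserves exact sequences of Fr\'echet spaces. So only $\Tor_n$ is nonzero, and
the evaluations at the points of $\Xi$ form a basis of it.

By Theorem \ref{dual}, $\omega$ maps $\Gamma^\vee_{G^\vee}$ onto
$\Hom(\Lambda,\Z)$. Hence $T^\vee$ permutes the lines of these evaluations
transitively. The kernel acts on them by distinct characters, since $\omega$
takes values in $\sqrt2\,\Q$ on $\Gamma^\vee$. This proves simplicity.
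\end{proof}

\section{The case of a handlebody}

Fix a handlebody $H$. We first choose a seed adapted to it. Cutting $F$ along
$g$ meridians gives a disk with $2g$ holes. Draw disjoint arcs
$m=m_0,m_1,\dots,m_{2g}=m'$ from $p_+$ to $p_-$, with one hole between any two
consecutive ones. They cut $F$ into $g$ annuli.

In each annulus draw an arc $c$ joining the two boundary circles, and its image
$c'$ under the Dehn twist about the core. We get $2g$ quadrilaterals, with sides
$c,m_{j-1},m_j,c'$. Split each by the diagonal from the common corner of
$m_{j-1}$ and $m_j$. The other diagonal is a loop bounding a disk in $H$. So,
inside $H$, one of the two triangles can be folded onto the other. Give them
straight paths, bases which correspond under the folding, and mutually reversed
words. In this section $T$ and $z$ refer to this seed.

\begin{lemma}\label{vacuum}
The element $z$ acts injectively on $N(H)$, and $N_G(H)[z^{-1}]$ is a module
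$N_\chi$ as in Lemma \ref{koszul}. The same holds for $\bar N(H)$.
\end{lemma}
\begin{proof}
Set $t=1$ and restrict to local systems which extend over $H$. The flags of each
triangle are two fixed opposite flags and the translate of one of them by a
generic element. So no variable vanishes identically. By (B), $z$ is injective.

Up to powers of its base, a variable of a triangle is a tripod
$a:V_\mu\otimes V_{\mu'}\to V_\lambda$ with $a(v_1\otimes v_{w_0})=v_u$. Folding
turns it into a nonzero multiple of $a$ composed with a braiding. The sign of
the braiding changes only this multiple, as $V_\lambda$ is simple. By Lemma
\ref{ext}(a) and (c), the folded tripod is proportional to the one with $w_0u$
in place of $u$. The elements $w_0u_{\ell-k}$ are the initial segments of the
reversed word. Thus corresponding tripods of the two triangles are monomials
which act proportionally on $\emptyset$.

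Work first with $\tilde G$, and let $\Lambda\subset\Gamma$ be generated by the
differences of their exponents. Then $\emptyset$ is an eigenvector of $\Lambda$
in the localized module. So $\Lambda$ is isotropic and has weight zero. Modulo
$\Lambda$ all the $m_j$ are trivial, and each annulus contributes three edges
and two triangles. Hence $\Gamma/\Lambda$ has $g(3r+2(\ell-r))=n$ generators,
and $\Lambda$ must be a direct summand of rank $n$. For $G$ use
$\Lambda\cap\Gamma_G$. The localized module is a nonzero quotient of the simple
module $N_\chi$, so it equals $N_\chi$.
\end{proof}

We now show how to recognize $\bar N(H)$ among all modules. Let $\gamma$ be one
of the $g$ meridian loops in (A). The substitution $B\mapsto R_{21}R$ embeds its
algebra $\cR$ in $U_q$, where we allow all $K_\lambda$, $\lambda\in P$. By the
Joseph--Letzter theorem \cite[7.1]{J}, one of the two extreme diagonal entries
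of $B$ in $V_\lambda$ becomes $K_{\pm2\lambda}$. We call it $k^\lambda$, and
$$U_q=\bigoplus_{\lambda\in P/2P}\cR[k^{-1}]K_\lambda.$$
The two entries next to $k^{\varpi_i}$, in its row and column, become Chevalley
generators times Cartan elements. We call all of these entries $e_i,f_i$, indexed
by the generators they give.

In $\cM[m^{-1}]$, the element $k^\lambda$ is the arc $k$ from $p_+$ to $p_-$
along $\gamma$, corrected by a power of $m$. The arcs $m$ and $k$, with the loop
along $\gamma$ at $p_+$ or at $p_-$, bound a triangle. Take $m,k$ as its bases.
By Lemma \ref{frame}, each $e_i$ and $f_i$ comes from one of these two
triangles, and its depth is a simple root. Every simple root occurs among the
$\beta_j$, so Lemma \ref{corner}(a) and (c) show that it is a multiple of a
monomial in some seed. Its exponent for $G^\vee$ is $b_i^{-2}$ times that for
$G$. Therefore Lemma \ref{local} applies to suitable powers of each of
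$k^{\varpi_i},e_i,f_i$.

Call a module {\it admissible} if, for each of the $g$ loops, the $k^{\varpi_i}$
act bijectively and the $e_i,f_i$ act locally nilpotently. For an
$\cA_G$-module we use powers which lie in $\cA_G$. The handlebody modules are
admissible. Indeed, $e_i$ and $f_i$ kill $\emptyset$, and $\emptyset$ is an
eigenvector of $k^\lambda$ with nonzero eigenvalue. By (\ref{ore}), $e_i,f_i$
are then locally nilpotent, and $k^\lambda$ is locally finite with nonzero
eigenvalues.

A character $\eta$ of $H_1(F;P/Q)$ acts on $\cA$. Let $\bar N^\eta$ be
$\bar N(H)$ twisted by $\eta$. Let $\bar N^\eta_h$ be its part of degree
$h\in H_1(H;P/X)$, which is an $\cA_G$-module.

\begin{lemma}\label{recognize}
Each $\bar N_h^\eta$ is simple, with nonzero localization at $z$. Its
isomorphism class determines, and is determined by, $h$ and the restriction of
$\eta$ to the classes of meridians with coefficients in $X/Q$. Every nonzero
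admissible right $\cA_G$-module contains some $\bar N_h^\eta$.
\end{lemma}
\begin{proof}
First let $G=\tilde G$. Let $L\ne0$ be admissible, and consider the first loop.
A vector of $L$ is killed by $e_i^j$ and $f_i^j$ for some $j$. So it is killed by
$E_i^jF_i^j$ and $F_i^jE_i^j$, multiplied by suitable Cartan elements. Up to
scalars these two products are
$$\prod_{l=1}^j\bigl(C_i-q_i^{\pm(2l-1)}K_{\alpha_i}
-q_i^{\mp(2l-1)}K_{\alpha_i}^{-1}\bigr),$$
where $C_i$ is the Casimir element of $U_{q_i}(sl_2)$. Taking the resultant in
$C_i$, we find a nonzero polynomial in $K_{2\alpha_i}$, with roots in
$q_i^{2\Z}$, which kills the vector. Thus the $k^\lambda$ act locally finitely.
In particular submodules of $L$ are admissible.

On a joint eigenvector, $K_{2\lambda}$ acts by
$\zeta(\lambda)e^{2\pi\ii(\lambda,\mu)}$, where $\mu\in P$ and $\zeta$ is a
character of $P/Q$. After twisting by $\zeta^{-1}$, the $\cR$-module which it
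generates extends to an integrable $U_q$-module. So it contains a finite
dimensional one \cite[6.3]{Lu}.

Consider row vectors $w$ with entries in this submodule, indexed by a basis of
the representation in the second tensor position of (\ref{double}). Letting $B$
act on them by $R_{21}B_1R_{12}$ gives a tensor product of $U_q$-modules. For a
suitable representation it contains an invariant vector $w\ne0$. This means
that $wR_{21}B_1R_{12}=\zeta w$, where $\zeta$ acts as a central element in the
first position. By (\ref{double}),
$$(wA)R_{21}(B_1-\zeta)=0.$$
The partial transpose of $R$ is invertible. Hence $B$ acts by $\zeta$ on every
entry of $wA\ne0$.

The vectors on which $B$ acts by $\zeta$ are preserved by the other handles,
because the product in (A) is braided and the ideal defined by $B=\zeta$ is
$U_q$-stable. Repeating the argument for each handle, we get a nonzero map
$\bar N^\eta\to L$.

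Apply this to a nonzero submodule of $\bar N^{\eta'}$. The image of $\emptyset$
is an eigenvector of $\Lambda$, whose character differs from that of $\emptyset$
by roots of unity. By Lemma \ref{vacuum}, the eigencharacters of the module have
multiplicity one and differ by powers of $t$. So the image is a multiple of
$\emptyset$, and $\bar N^{\eta'}$ is simple.

Now let $G$ be arbitrary. The holonomy matrices are invertible, so $\cA$ is
strongly graded by the finite group $H_1(F;P/X)$, with identity component
$\cA_G$. By Clifford's theorem $\bar N^\eta$ is semisimple over $\cA_G$. The
differences $m_j-m_{j-1}$ show that $\Lambda$ maps onto the classes of meridians.
Hence $\bar N_h^\eta[z^{-1}]$ is a simple $T$-module. As $z$ is injective,
$\bar N_h^\eta$ is simple.

The eigencharacters of $\Lambda\cap\Gamma_G$ determine the stated restriction of
$\eta$ by their roots of unity, and $h$ by their powers of $t$. Conversely, a
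character which is trivial on those classes can be absorbed by rescaling the
homogeneous parts of the module.

Finally, if $L$ is admissible, so is $L\otimes_{\cA_G}\cA$, by the Ore property.
It contains some $\bar N^\eta$. Since the grading is strong, the projection of
this submodule to $L\otimes1$ is nonzero.
\end{proof}

\begin{theorem}\label{handlebody}
$\Tor_j^{\cA_G}(\cD,N_G(H))$ is zero for $j\ne n$. For $j=n$ it is isomorphic to
$\bar N^\vee_{G^\vee}(H)$. The same holds with the two groups interchanged.
\end{theorem}
\begin{proof}
Call these modules $L_j$. Apply (\ref{transfer}) to powers of $e_i$ and $f_i$.
The localizations of $N_G(H)$ vanish, so $e_i^\vee,f_i^\vee$ act locally
nilpotently on $L_j$. Apply it to a power of $k^{\varpi_i}$. Now $N_G(H)$ equals
its localization, so the right side is again $L_j$. Thus all $L_j$ are
admissible.

Next apply (\ref{transfer}) to $z$. By Lemmas \ref{vacuum} and \ref{koszul},
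$L_j[(z^\vee)^{-1}]$ is zero for $j\ne n$ and simple for $j=n$. Lemma
\ref{recognize}, for $G^\vee$, shows that $L_j=0$ for $j\ne n$, and that $L_n$
contains a module $\bar N^\eta_h$ of that group. The quotient is admissible and
has zero localization, so it is zero.

It remains to find $\eta$ and $h$. A mapping class of $F$ which extends over $H$
preserves $N_G(H)$ and, by Theorem \ref{invariance}, $\cD$. So it preserves the
isomorphism class of $L_n$. Hence it fixes $h$ and the restriction of $\eta$ in
Lemma \ref{recognize}. Such mapping classes act on $H_1(H;\Z)$ through the whole
of $GL_g(\Z)$, and on the meridians by the dual representation. For $g\ge2$,
neither representation has nonzero invariants with coefficients in any abelian
group. So both parameters are trivial.
\end{proof}

\section{Proof of Theorem \ref{main}}

We may assume that $M$ is connected. Choose a Heegaard splitting
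$M=H_1\cup H_2$ of genus $g\ge2$. Let $C$ and $C^\vee$ be graded free
resolutions of $N_G(H_2)$ and $N^\vee_{G^\vee}(H_1)$. The map
$d\otimes f\otimes f'\mapsto(-1)^{(\nu(f),\nu(f'))}d\otimes f'\otimes f$ is an
isomorphism of double complexes
$$(\cD\otimes_{\cA_G}C)\otimes_{\cA^\vee_{G^\vee}}C^\vee\cong
(\cD\otimes_{\cA^\vee_{G^\vee}}C^\vee)\otimes_{\cA_G}C.$$
By Theorem \ref{handlebody}, each complex in parentheses has homology only in
degree $n$. Taking total homology in degree $n+j$ gives
\begin{equation}\label{derived}
\Tor_j^{\cA^\vee_{G^\vee}}\bigl(\bar N^\vee_{G^\vee}(H_2),N^\vee_{G^\vee}(H_1)\bigr)
\cong\Tor_j^{\cA_G}\bigl(\bar N_G(H_1),N_G(H_2)\bigr).
\end{equation}
For $j=0$, by (C), this reads $\cS_{G^\vee}(-M)\cong\cS_G(M)$. Reversing the
orientation amounts to replacing $t$ by $t^{-1}$, which does not change the
dimension. \hfill$\Box$

\begin{remark}
The higher groups in (\ref{derived}) are the homology of the derived skein
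module proposed in \cite[Remark 1]{GJS}. So Langlands duality holds for them as
well, in each degree.
\end{remark}

\section{Speculation}

Our isomorphism depends on a Heegaard splitting and on a sequence of moves
between seeds. We have not shown that it is independent of these choices, even
up to a scalar. If it is, it should respect the action of diffeomorphisms, and
it should be compared with the cocycle proposed in \cite{Pa}.

Jordan \cite{Jo} also predicts a refinement in which the grading of a skein
module is interchanged with its twisting by the center. The parameters $h$ and
$\eta$ of Lemma \ref{recognize} are this grading and this twisting for a
handlebody. It would be natural to follow them through Theorem
\ref{handlebody}; we have not done so here.

\end{document}
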